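\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Z}{Z^{(k)}_G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\ad}{ad}
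\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Asymptotic expansion of quantum invariants.]{The asymptotic expansion of the Witten-Reshetikhin-Turaev invariants of closed three manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every closed oriented three manifold and every compact, simple, simply connected Lie group, the Witten-Reshetikhin-Turaev invariant has a complete asymptotic expansion in the level $k$, whose phases are Chern-Simons invariants of flat connections. The expansion is in rational powers of $k$ and integer powers of $\log k$. Where the representation variety is clean, only half-integer powers occur, as the Asymptotic Expansion Conjecture predicts. In general that prediction is false: the invariant of the Hantzsche-Wendt manifold grows like $\sqrt k\log k$, and a manifold built from the figure eight knot has a term $k^{1/6}$. The proof develops a semiclassical calculus from the skein algebra of a Heegaard surface and expresses the invariant as a finite sum of oscillatory integrals with real analytic phases.
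\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the large level behaviour of the quantum invariants of an arbitrary closed, connected, oriented three manifold $X$. Throughout, $G$ is a compact, simple, simply connected Lie group with dual Coxeter number $h$. We write $\Z$ for the Reshetikhin-Turaev TQFT at level $k$ \cite{RT,T,BK}, normalized so that $\Z(S^1\times S^2)=1$. A change of 2-framing multiplies $\Z(X)$ by an invertible power series in $1/k$, so the framing will play no role.

Let $q_0,\ldots,q_\nu\in\R/\ZZ$ be the distinct Chern-Simons invariants of flat $G$-connections on $X$. For $\rho\in\Hom(\pi_1X,G)$ put $h^i_\rho=\dim H^i(X;\ad\rho)$. Andersen \cite{A} gave the predictions of Witten's path integral \cite{W} the following form.

\begin{conjecture}[Asymptotic Expansion Conjecture]\label{AEC}
There are $d_j\in\frac12\ZZ$ and $b_j,a_j^l\in\C$ such that
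\[\Z(X)\sim\sum_{j=0}^\nu e^{2\pi ikq_j}k^{d_j}b_j\Big(1+\sum_{l\geq1}a_j^lk^{-l/2}\Big).\]
\end{conjecture}

\begin{conjecture}[Growth Rate Conjecture]\label{GRC}
The exponent $d_j$ is the generic maximum of $\frac12(h^1_\rho-h^0_\rho)$ over the flat connections with Chern-Simons invariant $q_j$.
\end{conjecture}

The main theorems of \cite{A} treat these conjectures for finite order mapping tori. A weaker form of Conjecture \ref{AEC}, which allows arbitrary Puiseux series in $1/k$, is stated as an open problem in \cite{AHL}. We determine the correct form of the expansion and prove it for all $X$ and $G$.

Let us outline the method. A Heegaard splitting expresses $\Z(X)$ as a pairing $\langle\psi,T_f\psi\rangle$, where $\psi$ is the vector of a handlebody and $T_f$ represents the gluing map. The skein algebra of the surface acts on the same Hilbert spaces by uniformly bounded operators which commute to leading order (Section \ref{SK}). From this action we quantize smooth functions on the smooth part $\M$ of the moduli space of flat connections (Section \ref{QU}). Locally on $\M$ this quantization can be compared with pseudodifferential operators on $\R^n$. The comparisons form a covering space of $\M$, and since $\M$ is simply connected they can be chosen coherently (Section \ref{FR}). For such a choice both $\psi$ and $T_f\psi$ are WKB states (Section \ref{HB}). To avoid the singularities of the moduli space, we take the connected sum of $X$ with two copies of $S^1\times S^2$ and insert an operator which forces the connection to be irreducible on the new summands. This changes the invariant by a factor which can be divided out, and what remains is a finite sum of oscillatory integrals (Section \ref{LO}).

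Call $\rho$ \emph{clean} if $\Hom(\pi_1X,G)$ is a manifold near $\rho$ whose tangent space is the space of all cocycles $Z^1(\pi_1X;\ad\rho)$. Let $\delta_j$ be the maximum of $\frac12(h^1_\rho-h^0_\rho)$ over all $\rho$ with Chern-Simons invariant $q_j$. Our main result is the following.

\begin{theorem}\label{main}
For every $X$ and $G$ there are integers $m\geq1$, $l_0\geq0$ and complex numbers $c_{j,d,l}$ such that
\begin{equation}\label{exp}
\Z(X)\sim\sum_{j=0}^\nu e^{2\pi ikq_j}\sum_{d\in\frac1m\ZZ,\ d\leq\delta_j}\ \sum_{l=0}^{l_0}c_{j,d,l}\,k^d(\log k)^l .
\end{equation}
If all $\rho$ with Chern-Simons invariant $q_j$ are clean, then $c_{j,d,l}=0$ unless $l=0$ and $d\in\frac12\ZZ$. In particular, Conjecture \ref{AEC} holds whenever $\Hom(\pi_1X,G)$ is clean at every point.
\end{theorem}

The symbol $\sim$ means that for each real $D$ the sum of the terms with $d\geq -D$ differs from $\Z(X)$ by $O(k^{-D})$. A non-zero sum $\sum c_je^{2\pi ikq_j}$ does not tend to zero, so the coefficients are uniquely determined.

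Neither the logarithms nor the rational exponents can be dispensed with.

\begin{theorem}\label{ex}
Let $G=SU(2)$.
\begin{enumerate}
\item[(a)] For the flat Hantzsche-Wendt manifold $X_1$,
\[\Z(X_1)=(-1)^k\sqrt{\frac2r}\sum_{\substack{0<j<r\\ j\ \mathrm{odd}}}\cot\frac{\pi j}{2r}=(-1)^k\frac{\sqrt2}{\pi}\sqrt k\,\log k+O(\sqrt k),\]
where $r=k+2$. Hence Conjecture \ref{AEC}, its Puiseux series form and Conjecture \ref{GRC} all fail for $X_1$.
\item[(b)] There is a manifold $X_2$ with $c_{j,1/6,0}\neq0$ for some $j$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not identify the leading coefficients with Reidemeister torsion and spectral flow, and we do not prove in general that they are non-zero. What we retain of Conjecture \ref{GRC} is the upper bound $d\leq\delta_j$. Nor does our method give the exact cohomological formula of \cite{A} for finite order mapping tori.
\end{remark}

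We now discuss the earlier work closest to ours. For $SU(2)$, Conjecture \ref{AEC} is known for lens spaces \cite{J} and torus bundles \cite{J,AJ}. Hansen \cite{H} proved it for many Seifert manifolds; his main theorem excludes non-orientable bases of odd genus, the class to which $X_1$ belongs. Andersen, Han, Li, Misteg\aa rd, Sauzin and Sun \cite{AHL} proved it for Seifert homology spheres. Murakami \cite{Mu} obtained an expansion for negative definite plumbed manifolds, leaving the identification of the phases as a conjecture. Charles and March\'e \cite{CM} treated non-degenerate fillings of the figure eight knot.

Mapping tori with a marked point, chosen to make the moduli space smooth, were studied by Charles \cite{C}, Andersen and Petersen \cite{AP} and Ioos \cite{I}, under hypotheses on the fixed point set. The use of Malgrange's theorem at degenerate points, with the resulting possibility of logarithms, is already in \cite{AP}. Hansen \cite{H} reports an announcement by Andersen of a gauge theoretic proof for $SU(n)$ and all three manifolds, based on approximating handlebody states to all orders. We know of no written account of it.

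Several ideas used below come from elsewhere. Quantum invariants are treated as pairings of Lagrangian states in \cite{CM}. Curve operators are viewed as Toeplitz operators in \cite{A2,MP,D}, and the limit in Proposition \ref{skein}(d) is of the kind computed in \cite{MN}. Removing reducible connections by a connected sum is a familiar device in instanton Floer theory \cite{KM}. We work only with the combinatorial TQFT and do not use its identification with the gauge theory construction.

\section{The skein algebra and its action on $\Z(\Sigma)$.}\label{SK}

Put $r=k+h$ and $\hbar=1/(2\pi r)$. Scalars, vectors and operators are sequences indexed by all large $k$. A sequence is \emph{tempered} if its norm is $O(\hbar^{-m})$ for some $m$, and \emph{negligible} if this holds for all $m\in\ZZ$. A \emph{classical symbol} is a function $a(x;\hbar)\sim\sum_{j\geq0}\hbar^ja_j(x)$, the expansion holding in $C^\infty$. It is \emph{elliptic} where $a_0\neq0$.

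For a compact manifold $M$, let $\cO(M)$ be the ring of conjugation invariant functions on the scheme $\Hom(\pi_1M,G^\C)$. The Cartan involution gives $\cO(M)$ a real structure. A representation into $G$ is \emph{good} if its centralizer is the centre of $G$. Let $\Sigma$ be a closed oriented surface of genus $g\geq4$, and let $\M$ be the space of conjugacy classes of good representations of $\pi_1\Sigma$. We use three known facts.

\begin{enumerate}
\item[(M1)] A good representation is stable under the action of $G^\C$, with stabilizer the centre. In particular its orbit is a whole fibre of the map to $\Spec\cO$. For surface groups and free groups the good representations give smooth points of $\Spec\cO$ and fill an open subset of the real locus. The space $\M$ is a real analytic symplectic manifold of dimension $2n$, where $n=(g-1)\dim G$. See \cite{Go,Si}.
\item[(M2)] $\M$ is connected and simply connected. Indeed, it is the moduli space of regularly stable $G^\C$-bundles \cite{Ra}, for which see \cite[Section 3]{BMP}. (It is the quotient by a connected group, acting freely, of the complement of a subset of complex codimension at least two in an affine space.)
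\item[(M3)] The Chern-Simons line bundle $\cL\to\M$ has a unitary connection with curvature $-2\pi i\omega$, where $\omega$ is the symplectic form, and mapping classes act on it. If $\partial H=\Sigma$ for a handlebody $H$, the representations extending over $H$ form a closed, connected, analytic Lagrangian submanifold $L_H$, with a natural flat unit section $s_H$ of $\cL$. At a point of $L_H\cap L_{H'}$ we have $s_{H'}/s_H=e^{2\pi i\CS}$, where $\CS$ is the invariant of the flat connection on $H'\cup-H$. See \cite{F}.
\end{enumerate}

Let $R$ be the ring of convergent power series in $\hbar$. Let $\mathcal C$ be the ribbon category of finite rank modules for the quantum group of $G$ over $R$. The twist on its simple object $V_\lambda$ is
\[\theta_\lambda=\exp\big(\pi i(\lambda,\lambda+2\varpi)/r\big),\]
where $\varpi$ is half the sum of the positive roots and long roots have square length $2$. Every object is a sum of $V_\lambda$'s, and modulo $\hbar$ we recover the representation category of $G$. Each object and each morphism specializes, for all large $k$, to the modular category defining $\Z$. The Hermitian structures of these modular categories are specializations of one on $\mathcal C$ \cite{Ki}, and they are positive \cite{We}. Thus the TQFT is unitary, and $\cH=\Z(\Sigma)$ is a sequence of Hilbert spaces.

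Let $\Sk(M)$ be the $R$-module of $\mathcal C$-coloured ribbon graphs in $M$, modulo the relations which hold in a ball. The algebra $\A=\Sk(\Sigma\times I)$ acts on $\cH$. Fix a handlebody $H$ bounding $\Sigma$. Put $L=L_H$, and let $\psi\in\cH$ be the vector of $H$, scaled to have norm one. Let $\mu$ be the image in $\Spec\cO(\Sigma)$ of the Haar probability measure on $\Hom(\pi_1H,G)=G^g$. It is carried by $L$ and is positive on non-empty open subsets of $L$.

\begin{prop}\label{skein}
\begin{enumerate}
\item[(a)] Holonomy defines isomorphisms $\A/\hbar\A\cong\cO(\Sigma)$ and $\Sk(H)/\hbar\Sk(H)\cong\cO(H)$. We write $\sigma(a)$ for the image of $a\in\A$.
\item[(b)] Each $a\in\A$ acts by a bounded sequence of operators. Its adjoint is the action of an element $a^*\in\A$ with $\sigma(a^*)=\overline{\sigma(a)}$.
\item[(c)] For $a,b\in\A$ we have $[a,b]=-i\hbar c$, where $c\in\A$ and $\sigma(c)=\{\sigma(a),\sigma(b)\}$ on $\M$.
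\item[(d)] Each element of the kernel of $\cO(\Sigma)\to\cO(H)$ is $\sigma(a)$ for some $a$ with $a\psi=0$. For every $a\in\A$ we have $\langle\psi,a\psi\rangle\to\int\sigma(a)\,d\mu$.
\end{enumerate}
\end{prop}

The sign of $\CS$, and with it that of $\omega$, is an orientation convention. We fix it so that (c) holds as written.

\begin{proof}
(a) The skein module of a handlebody is spanned by spin networks on a bouquet of circles, with a simple colour on each circle and one coupon. By the Peter-Weyl theorem these give a basis of the invariant functions. This proves the claim for $H$, and also for $\Sigma^\circ\times I$, where $\Sigma^\circ$ is $\Sigma$ minus a disc. Let $w$ be the boundary word of $\Sigma^\circ$. Since $G^\C$ is reductive, $\cO(\Sigma^\circ)\to\cO(\Sigma)$ is onto, and its kernel is spanned by the functions $\rho\mapsto\tr((\rho_V(w)-1)\Phi(\rho))$, with $V$ a representation and $\Phi$ an equivariant map to $\operatorname{End}V$. Each of these is the difference of two graphs related by sliding a strand across the disc, so it vanishes in $\A/\hbar\A$.

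(b) Slice a graph into surface braids and coupons, counting cups and caps as coupons. Braids act unitarily. A coupon $\phi$ acts through a $*$-representation, so with norm at most $\tr(\phi^*\phi)^{1/2}$. The quantum trace lies in $R$ and is therefore bounded. The adjoint of a graph is its reflection with adjoint coupons.

(c) The two products differ by crossing changes. The double braiding is $1+4\pi^2i\hbar\,t+O(\hbar^2)$, where $t$ is the Casimir tensor. The resulting sum over crossings is Goldman's formula for the bracket of $\omega=\frac1{4\pi^2}\int_\Sigma(\cdot\wedge\cdot)$, in the form given for graphs in \cite{AMR}.

(d) The map $\A\to\Sk(H)$ is onto. If $\sigma(a)$ lies in the kernel, then by (a) some $a-\hbar a'$ maps to zero in $\Sk(H)$, and so annihilates $\psi$. For the limit, expand the image of $a$ in spin networks. One with a non-trivial colour is orthogonal to $\psi$ for large $k$ and has Haar integral zero.
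\end{proof}

We also recall how Dehn twists act \cite{T,BK}. For a non-separating curve $\gamma$, the space $\cH$ is an orthogonal sum indexed by the labels $\lambda$ at level $k$. The curve $\gamma$, coloured by a representation, acts on the $\lambda$-summand by the value of the character at $\exp(2\pi i(\lambda+\varpi)/r)$. The unitary operator $T_\gamma$ with eigenvalues $\theta_\lambda$ represents a Dehn twist $t_\gamma$, and $T_\gamma aT_\gamma^{-1}=t_\gamma(a)$ for $a\in\A$. For a word $f$ in such twists and their inverses, let $T_f$ be the corresponding product and let $X_f=fH\cup-H$. Up to the framing factor, and in any genus,
\begin{equation}\label{heeg}
\Z(X_f)=\Z(S^3)^{1-g}\langle\psi,T_f\psi\rangle .
\end{equation}
Here $\Z(S^3)$ is $r^{-\dim G/2}$ times an invertible power series in $1/r$.

\section{Quantization of smooth functions on the moduli space.}\label{QU}

Choose self-adjoint $Y_1,\ldots,Y_N\in\A$ whose symbols generate $\cO(\Sigma)$. The symbols identify the real locus of $\Spec\cO(\Sigma)$ with a set $\cR\subset\R^N$. Let $p_1,\ldots,p_s$ be real polynomials generating the ideal of relations. For $F\in C^\infty(\R^N)$ define the ordered function
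\[F(Y)=\sum_{t}F(t_1,\ldots,t_N)\,\Pi_1(t_1)\cdots\Pi_N(t_N),\]
where the $\Pi_j(t_j)$ are the spectral projections of $Y_j$. If $F=\int\hat F(\zeta)e^{i\zeta\cdot t}d\zeta$ has compact support, then
\[F(Y)=\int\hat F(\zeta)\cE(\zeta)\,d\zeta,\qquad\cE(\zeta)=e^{i\zeta_1Y_1}\cdots e^{i\zeta_NY_N}.\]
Fix a cube $K$ whose interior contains the closure of $\M$ and a compact set containing the products of the spectra. Then $\|F(Y)\|\leq C\|F\|_{C^{N+1}(K)}$. In all expansions below, each remainder is bounded by the appropriate power of $\hbar$ times finitely many seminorms of the functions involved.

\begin{lemma}\label{prod}
There are bidifferential operators $C_j$ and differential operators $C'_j$, with polynomial coefficients, such that
\[F(Y)F'(Y)\sim\sum_j\hbar^jC_j(F,F')(Y),\qquad F(Y)^*\sim\sum_j\hbar^j(C'_j\bar F)(Y).\]
Here $C_0(F,F')=FF'$, $C_0'=1$, and $C_1(F,F')-C_1(F',F)=-i\{F,F'\}$ on $\M$.
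\end{lemma}

\begin{proof}
Call a family of operators depending on real parameters $\zeta$ \emph{regular} if, for each $m$, it equals a polynomial in $\zeta$ with coefficients in $\A$ up to an error $O(\hbar^m\langle\zeta\rangle^{N_m})$. Products of regular families are regular. Since $[Y_j,\A]\subset\hbar\A$, Taylor's formula shows that conjugation by $e^{itY_j}$ changes a regular family by $\hbar$ times a regular family.

Put $Y'=e^{-itY_j}Y_ie^{itY_j}$. The group commutator $c=e^{isY'}e^{-isY_i}$ satisfies
\[\partial_sc=c\cdot e^{isY_i}\,i(Y'-Y_i)\,e^{-isY_i},\]
and the factor multiplying $c$ is $\hbar$ times a regular family. Iterating the integral equation shows that $c$ is $1-st[Y_i,Y_j]$ plus $\hbar^2$ times a regular family. Reordering exponentials therefore gives
\begin{gather*}
\cE(\zeta)\cE(\eta)=\cE(\zeta+\eta)\Big(1-\sum_{i>j}\zeta_i\eta_j[Y_i,Y_j]+\hbar^2b(\zeta,\eta)\Big),\\
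\cE(\zeta)^*=\cE(-\zeta)\big(1+\hbar b'(\zeta)\big),
\end{gather*}
with $b,b'$ regular. In the same way, for a polynomial $p$,
\[p(-i\partial_\zeta)\cE(\zeta)=\cE(\zeta)\big(p(Y)+\hbar b''(\zeta)\big)\]
with $b''$ regular. Every element of $\A$ equals some $p(Y)$ modulo $\hbar\A$. By induction on the order, multiplying $\cE$ on the right by a regular family thus amounts to applying to $\cE$ a series in $\hbar$ of differential operators with polynomial coefficients. Integrating against the Fourier transforms gives the expansions. The term $C_1$ is read off from the first order term above and Proposition \ref{skein}(c).
\end{proof}

Choose a tubular neighbourhood $\pi:\mathcal N\to\M$ in $\R^N$ with $\mathcal N\cap\cR=\M$. Choose a cutoff $\tau$ on $\mathcal N$ which equals $1$ near $\M$ and has support proper over $\M$. For $u\in C_c^\infty(\M)$ put $\Op(u)=(\tau\pi^*u)(Y)$.

\begin{lemma}\label{red}
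If $\supp F\cap\cR\subset\M$, then $F(Y)\sim\sum_j\hbar^j\Op(D_jF)$. Here $D_0F=F|_\M$, and each $D_j$ is a differential operator followed by restriction to $\M$.
\end{lemma}

\begin{proof}
We may take $F$ to have compact support. The function $F-\tau\pi^*(F|_\M)$ vanishes on $\cR$, and we write it as $\sum F_ip_i$. Near $\M$ this is done by Hadamard's lemma along the fibres of $\pi$, since the $dp_i$ span the conormal bundle. Away from $\cR$ we divide by $\sum p_i^2$. The $F_i$ depend linearly on $F$ and satisfy the same support condition. Their jets along $\M$ are given by differential operators applied to $F$. Now $p_i(Y)\in\hbar\A$, and every element of $\A$ has an expansion in ordered polynomials. By Lemma \ref{prod}, $(F_ip_i)(Y)$ is therefore asymptotic to $\sum_{j\geq1}\hbar^jF_{ij}(Y)$, where the $F_{ij}$ again satisfy the support condition. Iterate.
\end{proof}

Let $\Psi$ be the set of operators $A\sim\sum_j\hbar^j\Op(u_j)$, with all $u_j$ supported in one compact subset of $\M$. By the two lemmas, $\Psi$ is a $*$-algebra and is stable under multiplication by every $F(Y)$. Replacing $\Op(u)$ by $\frac12(\Op(u)+\Op(\bar u)^*)$, we assume from now on that $\Op(u)^*=\Op(\bar u)$. Polynomial approximation extends Proposition \ref{skein}(d) to
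\begin{equation}\label{haar}
\langle\psi,\Op(u)\psi\rangle\to\int u\,d\mu .
\end{equation}

We shall often use Duhamel's principle: an approximate solution of an evolution equation with unitary propagators differs from the exact one by at most the integral of the error.

\begin{prop}\label{calc}
The coefficients $u_j$ of $A\in\Psi$ are unique. The principal symbol $\sigma(A)=u_0$, the microsupport $\WF(A)=\overline{\bigcup\supp u_j}$ and the algebra $\Psi$ do not depend on the choice of generators. Conjugation by $T_f$ preserves $\Psi$ and transports $\sigma$ and $\WF$ by $f$.
\end{prop}

\begin{proof}
Suppose that $\|\Op(u)\|\to0$ and $u(p)\neq0$. By the product formula, $\|\Op(\chi)\|\to0$ for all $\chi$ supported near $p$. Let $A=\Op(v)$ with $v$ real, and let $\chi_t$ be $\chi$ transported by the Hamiltonian flow of $v$. The commutator formula and Duhamel's principle give $\Op(\chi_t)=e^{itA/\hbar}\Op(\chi)e^{-itA/\hbar}+O(\hbar)$. Such flows generate a transitive group, as $\M$ is connected. So $\|\Op(\chi)\|\to0$ for some $\chi\geq0$ which is non-zero on $L$, contradicting (\ref{haar}). This proves uniqueness.

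If we enlarge the list of generators, Lemma \ref{red} shows that the old $\Op(u)$ lies in the new $\Psi$, with symbol $u$ and microsupport in $\supp u$. By induction on the order, the two algebras agree. Any two lists may be compared with their union. The last assertion is the case of the lists $Y$ and $f(Y)$.
\end{proof}

Thus $\Psi$, modulo negligible operators, is the compactly supported part of a Hermitian differential star product on $(\M,\omega)$. From now on, identities between operators or vectors are understood modulo negligible ones. Parametrices and partitions of unity exist in $\Psi$ by the usual symbolic constructions. Egorov's theorem also holds: if $A\in\Psi$ is self-adjoint and $B\in\Psi$, then $e^{itA/\hbar}Be^{-itA/\hbar}\in\Psi$, with symbol and microsupport transported by the flow of $\sigma(A)$. To see this, solve the Heisenberg equation order by order and apply Duhamel's principle.

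For an open set $W\subset\M$, let $\Psi(W)$ consist of the $A\in\Psi$ with $\WF(A)\subset W$. For tempered vectors in $\cH$, or tempered operators with values in $\cH$, we write
\[J\equiv J'\text{ on }W\]
if $B(J-J')$ is negligible for all $B\in\Psi(W)$. This is a local condition on $W$.

\section{Local models and the covering space of frames.}\label{FR}

Give $\R^{2n}$ the form $d\xi\wedge dx$ and the trivial line bundle with connection $d-2\pi i\,\xi\cdot dx$. A \emph{lift} of a symplectomorphism will mean a lift to the line bundles which preserves metric and connection. For an open set $V\subset\R^{2n}$, let $\Psi_0(V)$ be the algebra of classical semiclassical pseudodifferential operators on $L^2(\R^n)$ with compact microsupport in $V$. We use the following standard facts \cite{GS,Zw}.

\begin{enumerate}
\item[(F1)] To a lifted germ of a symplectomorphism is attached a class of classical Fourier integral operators of order zero, which contains microlocally unitary ones. The lift fixes the constant in the phase function modulo $\ZZ$, and this suffices because $e^{i/\hbar}=1$. These operators compose as the lifted maps do. Those attached to the identity are the pseudodifferential operators. The elliptic ones carry elliptic classical Lagrangian distributions for a Lagrangian $\Lambda$ with flat section $s$ to those for the image of $(\Lambda,s)$. If $\Lambda=\{\xi=dS\}$ and $s=e^{2\pi iS}$, these distributions are the functions $a(x;\hbar)e^{iS(x)/\hbar}$ with $a$ elliptic.
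\item[(F2)] For self-adjoint $A\in\Psi_0(V)$, the operator $e^{iA/\hbar}$ is attached to a lift of the Hamiltonian flow. This lift fixes the fibre over any point where $\sigma(A)$ and $d\sigma(A)$ vanish.
\item[(F3)] A $*$-isomorphism of local symbol algebras covering a lifted symplectomorphism is, near a given point, conjugation by a microlocally unitary operator as in (F1). (One reduces to an automorphism equal to the identity modulo $\hbar$, which is locally inner by the Poincar\'e lemma.)
\item[(F4)] If $V$ is connected and a tempered operator $K$ commutes with $\Psi_0(V)$, there is a scalar sequence $c$ with $KA=cA$ for all $A\in\Psi_0(V)$. (The annihilation operators show that $K$ multiplies each coherent state by a scalar, and differentiating in the centre shows that this scalar is constant.)
\end{enumerate}

A \emph{chart} consists of a lifted symplectomorphism $\kappa$ from an open set $U\subset\M$ onto a cube in $\R^{2n}$, together with a $\C[[\hbar]]$-linear $*$-isomorphism
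\[\Psi(U)\to\Psi_0(\kappa U),\qquad A\mapsto A^\kappa,\]
which is compatible with principal symbols and microsupports. On a cube, every Hermitian star product is $*$-equivalent to the Moyal product \cite{GR,N}. So any lifted Darboux coordinates belong to a chart. We always assume that a chart extends to a larger cube. We can then choose self-adjoint $Q_j,P_j\in\Psi$ whose images are $x_j$ and $\hbar D_j=-i\hbar\partial_j$ near $\kappa(\overline U)$. Similarly, $b(Q)$ denotes an element whose image there is multiplication by the classical symbol $b(x;\hbar)$.

For $B\in\Psi(U)$ and $\zeta\in\R^n$, the operators $Be^{i\zeta\cdot Q}$ and $Be^{i\zeta\cdot P}$ lie in $\Psi(U)$, have microsupport in $\WF(B)$, and satisfy
\begin{equation}\label{weyl}
(Be^{i\zeta\cdot Q})^\kappa=B^\kappa e^{i\zeta\cdot x},\qquad(Be^{i\zeta\cdot P})^\kappa=B^\kappa e^{i\zeta\cdot\hbar D}.
\end{equation}
All remainders here are polynomially bounded in $\zeta$. Indeed, the right hand sides define approximate solutions of the relevant evolution equations, and Duhamel's principle applies.

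\begin{definition}
Let $W\subset U$ be open. A tempered operator $J:L^2(\R^n)\to\cH$ is an \emph{intertwiner} on $W$ if $AJ\equiv JA^\kappa$ on $W$ for all $A\in\Psi(W)$. It is a \emph{frame} if moreover $J^*AJ=A^\kappa$ for all $A\in\Psi(W)$.
\end{definition}

Both conditions are local, and depend only on $J$ modulo $\equiv$. Inserting a cutoff shows that $AJ\equiv JA^\kappa$ on $W$ for all $A$ microsupported in the chart. We do not require $J$ to be microlocally onto.

\begin{lemma}\label{gen}
\begin{enumerate}
\item[(a)] Suppose that $J$, $Jx_j$ and $J\hbar D_j$ are tempered, and that $Q_jJ\equiv Jx_j$ and $P_jJ\equiv J\hbar D_j$ on $W$ for all $j$. Then $J$ is an intertwiner on $W$.
\item[(b)] If $J$ is an intertwiner on a connected set $W$, there is a scalar sequence $c$ with $J^*AJ=cA^\kappa$ for all $A\in\Psi(W')$, on any connected $W'\Subset W$.
\end{enumerate}
\end{lemma}

\begin{proof}
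(a) Let $B\in\Psi(W)$. By (\ref{weyl}) and the hypothesis, the $t$-derivative of $Be^{it\zeta\cdot Q}Je^{-it\zeta\cdot x}$ is $O(\hbar^m\langle\zeta\rangle^{N_m})$ for all $m$. The same holds with $P$ and $\hbar D$. Hence, with such errors,
\[Be^{i\zeta\cdot Q}e^{i\eta\cdot P}J=BJe^{i\zeta\cdot x}e^{i\eta\cdot\hbar D}.\]
Write $A^\kappa=\int\hat a(\zeta,\eta)e^{i\zeta\cdot x}e^{i\eta\cdot\hbar D}d\zeta\,d\eta$ and integrate the identity against $\hat a$. By (\ref{weyl}) the result is $BAJ=BJA^\kappa$.

(b) Take a self-adjoint $B\in\Psi(W)$ equal to $1$ on $W'$, and put $K=J^*BJ$. For $A\in\Psi(W')$ we have $KA^\kappa=J^*AJ$. Taking adjoints gives $A^\kappa K=J^*AJ$ as well. Apply (F4).
\end{proof}

Two frames $(\kappa,J)$ and $(\kappa',J')$ are \emph{equivalent at $p$} if $J'\equiv J\Phi$ near $p$, for a microlocally unitary $\Phi$ attached to the lifted map $\kappa\kappa'^{-1}$. By (F1) this is an equivalence relation, and it persists at nearby points. Let $\fF$ be the set of equivalence classes at all points of $\M$, with the topology in which frames define open local sections.

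\begin{prop}\label{cover}
The projection $\fF\to\M$ is a covering, trivial over each chart. Consequently every point of $\fF$ lies on a unique continuous section over $\M$.
\end{prop}

\begin{proof}
Fix a chart on $U$. By (F3), each frame at a point of $U$ is equivalent to a frame $J$ for this chart, defined on a small box $W$.

We first extend $J$ to $U$. Let $A$ be one of the $Q_j,P_j$, and put
\[J_t=e^{itA/\hbar}Je^{-itA^\kappa/\hbar}.\]
By Egorov's theorem on both sides, $J_t$ is a frame on a translate $W_t$ of $W$, as long as the translates stay in the chart. Also
\[\partial_tJ_t=\tfrac i\hbar\,e^{itA/\hbar}(AJ-JA^\kappa)e^{-itA^\kappa/\hbar}\equiv0\quad\text{on }W_t.\]
A point of $W_s\cap W_t$ lies in all intermediate translates, so $J_s\equiv J_t$ on $W_s\cap W_t$. A partition of unity glues the $J_t$ to a frame on a box elongated in one direction. We carry this out in a slightly larger cube, in each of the $2n$ directions in turn, and obtain a frame on $U$.

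Next suppose that two frames $J,J'$ on $U$ are equivalent at one point. Then $\Phi$ is a pseudodifferential operator. Since both frames intertwine and $J^*AJ=A^\kappa$, it commutes with all $A^\kappa$ near that point. So it is a classical constant $\gamma(\hbar)$ there, which we may take to have modulus one. The intertwiner $D=J'-\gamma J$ vanishes near the point. The derivative formula above gives $D\equiv e^{iA/\hbar}De^{-iA^\kappa/\hbar}$ on $U$, for all self-adjoint $A\in\Psi(U)$. By Egorov's theorem, $D\equiv0$ on all of $U$.

Thus the frames on $U$ define sections which cover $\fF|_U$, and any two of them are equal or disjoint. The last assertion follows from (M2).
\end{proof}

\section{The handlebody vector and the Dehn twists.}\label{HB}

\begin{definition}
Let $\fs$ be a continuous section of $\fF$, and let $\Lambda\subset\M$ be a closed Lagrangian submanifold with a flat unit section $s$ of $\cL$. A tempered vector $v\in\cH$ is a \emph{WKB state} for $(\Lambda,s)$, relative to $\fs$, if $v\equiv0$ on $\M\setminus\Lambda$ and if $v\equiv J\varphi$ near each point of $\Lambda$. Here $(\kappa,J)$ represents $\fs$, and $\varphi$ is an elliptic classical Lagrangian distribution for $\kappa(\Lambda,s)$.
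\end{definition}

By (F1), the condition does not depend on the representative $(\kappa,J)$.

\begin{prop}\label{wkb}
There are a section $\fs$ and a positive sequence $c$, with a positive limit, such that $c^{-1/2}\psi$ is a WKB state for $(L,s_H)$ relative to $\fs$.
\end{prop}

\begin{proof}
By Proposition \ref{skein}(d) there are $a_1,\ldots,a_m\in\A$ with $a_i\psi=0$, whose symbols generate the kernel of $\cO(\Sigma)\to\cO(H)$. By (M1) these symbols cut out $L$ in $\M$, and their differentials span its conormal bundle. A parametrix shows that $\psi\equiv0$ off $L$. If $A\in\Psi$ and $\sigma(A)$ vanishes on $L$, then $A=\sum\Op(u_i)a_i+\hbar A'$ with $A'\in\Psi$. Hence
\begin{equation}\label{ann}
A\psi=\hbar A'\psi .
\end{equation}

Let $p\in L$. Take a chart on $U$, centred at $p$, in which $L=\{\xi=0\}$ and $s_H=1$. By iterating (\ref{ann}), we find for each $A\in\Psi$ a classical symbol $b(x;\hbar)$ with $A\psi\equiv b(Q)\psi$ on $U$. The expansion of $b$ is unique. For if $b=\hbar^mb_m+\cdots$ and $B\in\Psi(U)$, then (\ref{haar}) gives
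\[\hbar^{-2m}\|Bb(Q)\psi\|^2\to\int|\sigma(B)b_m|^2d\mu .\]
In particular $P_j\psi\equiv\hbar b_j(Q)\psi$. From $[P_i,P_j]\psi\equiv0$ and uniqueness we get $\partial_ib_j=\partial_jb_i$. So $b_j=\partial_j\vartheta$ for a complex classical symbol $\vartheta$, and
\[\psi'=e^{-i\vartheta}(Q)\psi\quad\text{satisfies}\quad P_j\psi'\equiv0\text{ on }U.\]

We now build a frame from $\psi'$. Say $\kappa U=(-4\epsilon,4\epsilon)^{2n}$, and let $U'$ correspond to $(-\epsilon,\epsilon)^{2n}$. For $\eta\in(-3\epsilon,3\epsilon)^n$ put $v_\eta=e^{i\eta\cdot Q/\hbar}\psi'$. Egorov's theorem gives, uniformly in $\eta$,
\[P_jv_\eta\equiv\eta_jv_\eta,\qquad-i\hbar\partial_{\eta_j}v_\eta\equiv Q_jv_\eta\qquad\text{on }U'.\]
The first relation implies that $v_\eta\equiv0$ on $U'$ when $\eta\notin(-2\epsilon,2\epsilon)^n$. Choose $\tau\in C_c^\infty((-3\epsilon,3\epsilon)^n)$ equal to $1$ on $[-2\epsilon,2\epsilon]^n$, and put
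\[J_0\varphi=(2\pi\hbar)^{-n}\int\tau(\eta)\Big(\int e^{-ix\cdot\eta/\hbar}\varphi(x)\,dx\Big)v_\eta\,d\eta .\]
Integration by parts verifies the hypotheses of Lemma \ref{gen}(a), so $J_0$ is an intertwiner on $U'$. Substituting $\eta=\hbar\zeta$ and using (\ref{weyl}) gives $J_0\tau\equiv\psi'$ on $U'$. Hence $\psi\equiv J_0(\tau e^{i\vartheta})$ there.

Shrink $U'$ slightly. By Lemma \ref{gen}(b), $J_0^*AJ_0=cA^\kappa$, and so
\[\langle\psi,A\psi\rangle=c\,\langle\tau e^{i\vartheta},A^\kappa\tau e^{i\vartheta}\rangle\qquad(A\in\Psi(U')).\]
Taking $A=B^*B$ and using (\ref{haar}), we see that $c$ may be taken positive and has a positive limit. Thus $c^{-1/2}J_0$ is a frame, and $\tilde\psi=c^{-1/2}\psi$ has the required form near $p$.

Fix one point $p$, with its sequence $c$, and let $\fs$ be the section through this frame. The set of points of $L$ near which $\tilde\psi$ has the required form is open and non-empty. Since $L$ is connected, it remains to show that this set is closed. Take a point in its closure, with $U'$ and $\vartheta$ as above. By Proposition \ref{cover}, $\fs$ is represented on $U'$ by a frame $J$. Near some $p'\in L\cap U'$ we have $\tilde\psi\equiv Ja$ with $a(x;\hbar)$ elliptic. The equations $P_j\psi\equiv\hbar(\partial_j\vartheta)(Q)\psi$ force $a=\gamma e^{i\vartheta}$ there, for an elliptic classical constant $\gamma$. The vector
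\[w=e^{-i\vartheta}(Q)\big(\tilde\psi-J(\gamma\tau e^{i\vartheta})\big)\]
vanishes near $p'$ and satisfies $P_jw\equiv0$ on $U'$. So it vanishes off $L$. By Egorov's theorem, the set on which it vanishes is invariant under the translations along $L$ generated by the $P_j$. Therefore $w\equiv0$ on $U'$.
\end{proof}

\begin{prop}\label{twist}
For any section $\fs$, the operator $T_f$ takes WKB states for $(\Lambda,s)$ to WKB states for $f(\Lambda,s)$, relative to the same section.
\end{prop}

\begin{proof}
It suffices to treat $T=T_\gamma$ and its inverse. Put $t=t_\gamma$. By Proposition \ref{calc}, $T$ acts on frames by
\[(\kappa,J)\mapsto(\kappa t^{-1},TJ),\qquad A^{\kappa t^{-1}}=(T^{-1}AT)^\kappa .\]
This gives an automorphism of $\fF$ covering $t$, and we must show that it preserves $\fs$. As $\M$ is connected, it is enough to show that it fixes the fibre of $\fF$ over one point.

Choose a handlebody $H'$ in which $\gamma$ bounds a disc, and let $p\in L_{H'}$. The twist extends over $H'$ and acts trivially on $\pi_1H'$. It therefore fixes $p$ and the vector $s_{H'}(p)$, and so acts trivially on $\cL_p$. The holonomy around $\gamma$ at $p$ is trivial.

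Let $Y_\gamma$ be the list of real and imaginary parts of the curve operators of $\gamma$ for the fundamental representations. These commute. By Schwarz's theorem \cite{Sc}, there is a smooth real function $F$ of the corresponding characters which equals $\frac12(x,x)$ at $\exp(2\pi ix)$ for small $x$. For $x=(\lambda+\varpi)/r$ we have
\[\theta_\lambda=\gamma_0\,e^{i(x,x)/2\hbar},\qquad\gamma_0=e^{-\pi i(\varpi,\varpi)/r}.\]
The point $x$ lies in the fundamental alcove, so it is small when the characters are close to their values at the identity. Hence
\[T\chi(Y_\gamma)=\gamma_0e^{iF(Y_\gamma)/\hbar}\chi(Y_\gamma)\]
for a cutoff $\chi$ equal to $1$ near those values.

We may include $Y_\gamma$ among the generators. So we can choose a self-adjoint $A\in\Psi$, microsupported in a chart around $p$, which agrees with $F(Y_\gamma)$ near $p$. Both $\sigma(A)$ and $d\sigma(A)$ vanish at $p$, so the flow fixes $p$. Egorov's theorem and Duhamel's principle give $TB=\gamma_0e^{iA/\hbar}B$ whenever $\WF(B)$ is close to $p$.

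Comparing the conjugations by $T$ and by $e^{iA/\hbar}$, we see that $t$ agrees near $p$ with the symplectomorphism quantized by $e^{iA/\hbar}$. Their lifts agree over $p$ by (F2), and hence near $p$. Finally, for every frame $J$ in this chart,
\[TJ\equiv\gamma_0e^{iA/\hbar}J\equiv J\,\gamma_0e^{iA^\kappa/\hbar}\quad\text{near }p.\]
Since $\gamma_0$ is a classical constant, $(\kappa t^{-1},TJ)$ is equivalent to $(\kappa,J)$ at $p$.
\end{proof}

\section{Localization of the quantum invariant.}\label{LO}

\begin{prop}\label{pair}
Let $c$ be as in Proposition \ref{wkb}. For $A\in\Psi$ we have a finite sum
\[\langle\psi,AT_f\psi\rangle=c\sum_i\int_{\R^n}e^{iS_i(x)/\hbar}a_i(x;\hbar)\,dx+O(\hbar^\infty).\]
The terms correspond to points $p_i\in\WF(A)\cap L\cap fL$. The phase $S_i$ is real analytic and depends only on $p_i$. The $a_i$ are classical symbols, with supports in arbitrarily small prescribed neighbourhoods of the points $x(p_i)$.

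The critical locus of $S_i$, as an analytic space, is the germ of $\Hom(\pi_1X_f,G)/G$ at $p_i$. On it $S_i=\CS$ modulo $\ZZ$, and the kernel of the Hessian at $\rho$ is $H^1(X_f;\ad\rho)$. If $\WF(A)\cap L\cap fL$ is a single point at which $\sigma(A)\neq0$, then one term suffices, and its amplitude is elliptic at that point.
\end{prop}

\begin{proof}
By Propositions \ref{wkb} and \ref{twist}, the vectors $c^{-1/2}\psi$ and $c^{-1/2}T_f\psi$ are WKB states relative to one section $\fs$, for $(L,s_H)$ and $(fL,s_{fH})$ respectively. Decompose $A$ by a fine partition of unity. The pieces microsupported away from $L$ or from $fL$ contribute negligibly.

Near a point of $L\cap fL$, choose analytic Darboux coordinates in which $L=\{\xi=0\}$ and $s_H=1$. The two tangent spaces have a common Lagrangian complement. After a linear change we thus have $fL=\{\xi=dS\}$ and $s_{fH}=e^{2\pi iS}$, with $S$ analytic. Represent $\fs$ by a frame $J$ in such a chart. The piece $A_i$ contributes
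\[c\,\langle Ja,A_iJ(a'e^{iS/\hbar})\rangle=c\,\langle a,A_i^\kappa(a'e^{iS/\hbar})\rangle,\]
with $a,a'$ elliptic. This is an integral of the stated form, with leading amplitude $\bar a_0a_0'\,\sigma(A_i)(x,dS)$. The equations $dS=0$ define $L\cap fL$. The remaining assertions follow from van Kampen's theorem and (M3).
\end{proof}

We now remove the restriction to good representations. Give $X$ a Heegaard splitting along a surface $\Sigma_1$ of genus $g_1\geq2$, with handlebody $H_1$ and vector $\psi_1$. Write the gluing map $f$ as a word in twists along non-separating curves which avoid a disc. Let $H_2$ be a handlebody of genus two, with boundary $\Sigma_2$ and vector $\psi_2$. We apply the preceding sections to the boundary connected sum $H$ of $H_1$ and $H_2$. Thus
\[\Sigma=\Sigma_1^\circ\cup\Sigma_2^\circ,\qquad n=(g_1+1)\dim G,\qquad X_f=X\,\#\,2(S^1\times S^2).\]

For $i=1,2$ choose a list $Y^{(i)}$ of self-adjoint skeins in $\Sigma_i^\circ\times I$ whose symbols generate $\cO(\Sigma_i^\circ)$. By (M1) we can choose a smooth compactly supported $\chi\geq0$ whose support meets the real locus of $\Spec\cO(\Sigma_2^\circ)$ only in good representations. We also arrange that $\chi>0$ at some good representation of $\pi_1H_2$.

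\begin{lemma}\label{stab}
The operator $\chi(Y^{(2)})$ lies in $\Psi$. For any smooth $F$,
\begin{equation}\label{ratio}
\langle\psi_1,F(Y^{(1)})T_f\psi_1\rangle=\frac{\langle\psi,F(Y^{(1)})\chi(Y^{(2)})T_f\psi\rangle}{\langle\psi,\chi(Y^{(2)})\psi\rangle}.
\end{equation}
The denominator is $c$ times an elliptic classical constant.
\end{lemma}

\begin{proof}
Include both lists among the generators. By Lemma \ref{red}, we must show that a real point of $\Spec\cO(\Sigma)$ lying over $\supp\chi$ belongs to $\M$. Represent it by $\rho:\pi_1\Sigma\to G^\C$. By (M1) we may conjugate $\rho$ so that its restriction to $\pi_1\Sigma_2^\circ$ is a good representation into $G$. Then $\rho$ is stable. Since the point is real, $\rho$ is conjugate to its image under the Cartan involution. The conjugating element centralizes the restriction, so it is central. Hence $\rho$ takes values in $G$, and it is good.

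For graphs $a_i$ in $\Sigma_i^\circ\times I$, the connected sum formula in the double of $H$ gives
\[\langle\psi,a_1a_2\psi\rangle=\langle\psi_1,a_1\psi_1\rangle\langle\psi_2,a_2\psi_2\rangle .\]
At a fixed level, $F$ and $\chi$ agree with polynomials on the finitely many relevant eigenvalues, and each $T_\gamma^{\pm1}$ is a polynomial in the curve operators of $\gamma$. So the formula applies to $a_1=F(Y^{(1)})T_f$ and $a_2=\chi(Y^{(2)})$, which commute. Dividing by the case $a_1=1$ gives (\ref{ratio}). The last assertion is Proposition \ref{pair} for $f=1$, where all the phases vanish, together with (\ref{haar}).
\end{proof}

Take $F=1$. The sequence $c$, about which we know only the limit, cancels in (\ref{ratio}). Combining with (\ref{heeg}) for $\Sigma_1$, we arrive at the following formula.

\begin{theorem}\label{osc}
With phases $S_i$ as in Proposition \ref{pair}, and compactly supported classical amplitudes $a_i$,
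\[\Z(X)=r^{\frac n2-\dim G}\sum_i\int_{\R^n}e^{2\pi irS_i(x)}a_i(x;\hbar)\,dx+O(r^{-\infty}).\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We use the following theorem \cite{Ma}, \cite[Chapters 6--7]{AGV}. Let $S$ be real analytic near a critical point $x_0\in\R^n$. Then there are a neighbourhood of $x_0$ and an integer $m$ such that, for all smooth $a$ supported in that neighbourhood,
\[\int e^{itS}a\,dx\sim e^{itS(x_0)}\sum_{d\in\frac1m\ZZ,\ d\leq0}\ \sum_{l=0}^{n-1}c_{d,l}(a)\,t^d(\log t)^l\qquad(t\to\infty).\]
Choose the supports in Theorem \ref{osc} inside such neighbourhoods. Apply the theorem to each coefficient of each $a_i$, and bound the remainders of the $a_i$ trivially. A flat connection on $X_f$ has the same Chern-Simons invariant as its restriction $\rho$ to $X$, so each critical value is one of the $q_j$. Substituting $r=k+h$ gives an expansion of the form (\ref{exp}).

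A good representation of $\pi_1X_f=\pi_1X*F_2$ which restricts to $\rho$ has
\[\dim H^1(X_f)=\dim Z^1(\pi_1X;\ad\rho)+\dim G=h^1_\rho-h^0_\rho+2\dim G .\]
This is the corank of the Hessian. By stationary phase in the non-degenerate directions, the corresponding term in Theorem \ref{osc} is $O(r^{(h^1_\rho-h^0_\rho)/2})$, once the support is small enough. Hence $d\leq\delta_j$.

Locally the critical set is $(\Hom(\pi_1X,G)\times G^2)/G$, where $G$ modulo its centre acts freely. If $\rho$ is clean, this is a manifold whose dimension is the corank. The phase is then Morse-Bott, and stationary phase produces only half-integer powers and no logarithms.
\end{proof}

\begin{remark}
One may replace $F(Y^{(1)})$ in (\ref{ratio}) by any skein in $\Sigma_1^\circ\times I$. So Theorem \ref{main} also holds when $X$ contains a framed link with colours independent of $k$.
\end{remark}

\section{Logarithms and fractional powers.}\label{EX}

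In this section $G=SU(2)$ and $r=k+2$. We index the labels by $1\leq a<r$, so that
\[S_{ab}=\sqrt{2/r}\,\sin(\pi ab/r),\qquad\theta_a=e^{\pi i(a^2-1)/2r},\qquad S^2=1 .\]

\begin{proof}[Proof of Theorem \ref{ex}(a)]
Consider the plumbing tree with two adjacent vertices of framing $0$, each carrying two leaves of framings $2$ and $-2$. Its boundary is the union of two twisted $I$-bundles over the Klein bottle, glued so as to exchange the two Seifert fibrations. This is the Hantzsche-Wendt manifold $X_1$. The linking matrix has signature zero, and the surgery formula gives
\[\Z(X_1)=\sum_{a,b}v_aS_{ab}v_b,\qquad v_a=\frac{|A_a|^2}{S_{1a}},\qquad A_a=\sum_bS_{1b}\theta_b^2S_{ba}.\]
By the reciprocity formula for Gauss sums,
\[\Gamma(j):=\sum_{b\bmod2r}e^{\pi i(b^2+jb)/r}=\sqrt r\,e^{\pi i/4}e^{-\pi ij^2/4r}\big(1+(-1)^{r+j}\big).\]
Since $|A_a|=|\Gamma(a-1)-\Gamma(a+1)|/2r$, we find
\[v_a=\begin{cases}\sqrt{2/r}\,\tan(\pi a/2r)&r+a\text{ odd},\\0&r+a\text{ even}.\end{cases}\]
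Summing a geometric series shows that $v=S\epsilon$, where $\epsilon_b=(-1)^{b-1}$. Hence $\Z(X_1)=\sum_a\epsilon_av_a$, which is the stated sum with $j=r-a$. The estimate follows from $\cot x=1/x+O(1)$ on $(0,\pi/2)$.

A sequence of size $\sqrt k\log k$ is $O(k^d)$ only if it is $o(k^d)$. It therefore has no expansion in powers of $k$ alone.
\end{proof}

For the second example, let $E$ be the exterior of the figure eight knot, with meridian $m$ and longitude $\ell$. Given a representation, diagonalize $m$ and $\ell$, with first entries $e^{i\alpha}$ and $e^{i\beta}$ and with $0\leq\alpha\leq\pi$. We recall the following from \cite{Kl,CM}. The abelian representations have $\beta=0$. At the non-central ones $H^1(E;\ad)$ is a line detected by $d\alpha$, since the Alexander polynomial has no root on the unit circle. The irreducible characters form a circle, along which the character scheme is smooth. This circle is immersed onto the curve
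\[\cos\beta=\cos4\alpha-\cos2\alpha-1,\qquad\pi/3\leq\alpha\leq2\pi/3 .\]
The function $\alpha$ attains the value $2\pi/3$ at a single point of the circle. This is a non-degenerate maximum, and $\beta=\pi$ there. With $y=\cos2\alpha\in[-1,-\frac12]$, differentiation gives
\begin{equation}\label{slope}
\Big(\frac{d\beta}{d\alpha}\Big)^2=\frac{4(1-4y)^2}{(3-2y)(-1-2y)}>1 .
\end{equation}

Let $E'$ be the Seifert manifold over the disc with
\[\pi_1E'=\langle c_1,c_2,z\mid z\text{ central},\ c_1^3=z^{-1},\ c_2^3=z\rangle .\]
Its boundary group is generated by $z$ and $c_1c_2$. Define $X_2$ by gluing $E$ to $E'$ so that $c_1c_2=m$ and $z=m\ell$.

\begin{lemma}\label{reps}
All representations of $\pi_1X_2$ are clean, apart from three conjugacy classes. These three are irreducible, the local ring of the character scheme at each is $\R[t]/(t^2)$, and their Chern-Simons invariants are distinct.
\end{lemma}

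\begin{proof}
Suppose first that $\rho$ is non-abelian on $E'$. Then $\rho(z)=\pm1$, and $c_1,c_2$ lie in a fixed conjugacy class, of angle $\pi/3$ or $2\pi/3$. So $H^1(E';\ad)$ is a line detected by the angle $\alpha\in(0,2\pi/3)$ of $c_1c_2$. Since $\alpha+\beta\in\pi\ZZ$, the restriction to $E$ is irreducible. An infinitesimal deformation has $d\alpha+d\beta=0$. By (\ref{slope}) it is trivial on $E$, and hence on $E'$. The Mayer-Vietoris sequence gives $h^1_\rho=1$, and this class is realized by bending along the torus. Thus $\rho$ is clean.

Now let $\rho$ be abelian on $E'$, so that $\rho(m)^3=1$. If $\rho(m)=1$, then $\rho$ is trivial on $\pi_1E$ and factors through the quotient of $\pi_1X_2$ by the normal closure of $\pi_1E$, which is $\ZZ/3$. A cocycle $u$ restricts to a homomorphism on $\pi_1E$, so $u(\ell)=0$ and $u(z)=u(m)$. On the trivial summands of $\ad\rho$ we have $3u(m)=u(c_1^3c_2^3)=0$. On a non-trivial summand $u(z)=0$, because $z$ commutes with $c_1$. So $u$ descends to $\ZZ/3$, and $h^1_\rho=0$.

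Otherwise $\alpha=2\pi/3$ and $\beta\in\{0,\pi\}$, so $\rho(z)$ is not central. Every deformation of $\rho$, over any Artin ring, is then diagonal on $\pi_1E'$ in an eigenbasis of $z$. It has $m^3=1$, and is determined on $\pi_1E'$ by the value of $z$. So the deformations of $\rho$ are those of $\rho|_E$ with $\alpha$ constant. If $\rho|_E$ is abelian, there are none. If it is irreducible, the local ring is $\R[t]/(t^2)$, because the maximum of $\alpha$ is non-degenerate. In this last case there are three classes, given by the three solutions of $\rho(c_1)^3=\rho(z)^{-1}$.

Their restrictions to $E'$ lie on the circle of abelian representations with $\rho(m)$ fixed. In passing from one to the next, the boundary holonomy runs once around the curve $\alpha=2\pi/3$ in the moduli space of the torus. This curve bounds area $2/3$, the total area being $1$. By \cite{KK}, the difference of the Chern-Simons invariants is given by the holonomy of the Chern-Simons line bundle around the curve. So consecutive invariants differ by $\pm2/3$, with a fixed sign.
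\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}(b)]
Let $\rho_0$ be one of the three degenerate classes, with Chern-Simons invariant $q$. Take a Heegaard splitting of $X_2$ of genus $g_1\geq4$, and put $n_1=(g_1-1)\dim G$. Let $F$ be a cutoff which equals $1$ near $\rho_0$ and has small support. We split (\ref{heeg}) by inserting $F(Y^{(1)})$ and $(1-F)(Y^{(1)})$.

The point $\rho_0$ is good on $\Sigma_1$. So Lemma \ref{red} and Proposition \ref{pair} apply to the first part directly on $\Sigma_1$. They give one integral over $\R^{n_1}$, with elliptic amplitude. By Lemma \ref{reps} and the splitting lemma, its phase is $q+t^3$ plus a non-degenerate quadratic form in the other $n_1-1$ variables. Since $\int_\R e^{it^3}dt\neq0$, the first part is
\[Ce^{2\pi irq}\,r^{n_1/2}\,r^{-(n_1-1)/2}\,r^{-1/3}(1+o(1))=Ce^{2\pi irq}r^{1/6}(1+o(1)),\qquad C\neq0 .\]

To the second part we apply Lemma \ref{stab} and Proposition \ref{pair}. By Lemma \ref{reps}, its terms with phase $q$ come from clean representations only, so they contain only half-integer powers. Hence the coefficient of $e^{2\pi ikq}k^{1/6}$ in (\ref{exp}) is non-zero.
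\end{proof}

\end{document}
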